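# Convex decompositions of rotation sets in higher genus: the sharp hypothesis and the sharp bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guihéneuf showed that the rotation set of a homeomorphism of a closed surface of genus $g\ge2$ is a finite union of convex sets when it spans the homology, and conjectured that this hypothesis is unnecessary. We prove a structure theorem for every homeomorphism isotopic to the identity. It gives a finite convex decomposition whenever the intersection form on the span of the rotation set has kernel of dimension at most one. For every larger possible dimension we construct a rotation set that is not a countable union of convex sets, so the conjecture fails in every genus. We also determine the optimal number of pieces in the spanning case, which is of order $3^{g/3}$.

## 1. Introduction

Let $S$ be a closed oriented surface of genus $g\ge2$. Equip $H=H_1(S;\mathbb R)$ with a norm and with the intersection form $\wedge$. Let $f\in\mathrm{Homeo}_0(S)$, and let $F$ be its lift to the universal cover $\tilde S$ that commutes with deck transformations. Fix a continuous $h:\tilde S\to H$ with $h(Tx)=h(x)+[T]$ for every deck transformation $T$, and put
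$$\Delta_n(x)=h(F^n\tilde x)-h(\tilde x)\qquad(x\in S,\ n\in\mathbb Z).$$
The *rotation set* $\operatorname{rot}(f)$ is the compact set of limits of $\Delta_{n_q}(x_q)/n_q$ with $n_q\to+\infty$.

Let $E$ be the set of vectors $\int\Delta_1\,d\mu$ with $\mu$ ergodic, and write $\rho(z)\in E$ for the rotation vector of a periodic point $z$. It is standard that $F$ has a fixed point and that $E\subset\operatorname{rot}(f)\subset\operatorname{conv}E$ [Po].

### Previous results

The ergodic set $E$ was described by Guihéneuf–Militon [GM] and García-Sassi–Guihéneuf–Lessa [GGL]. For $\operatorname{rot}(f)$ itself, the strongest results I know are the following.

* Alonso, Brum and Passeggi [ABP] proved that, for an open and dense set of $f$, it is a union of at most $2^{5g-3}$ convex sets. They gave examples needing $2^{\lfloor g/2\rfloor}$.
* The main theorem of Guihéneuf [G2], based on [G1], states that if $\operatorname{rot}(f)$ spans $H$, then it is a union of at most $\max(g,\lfloor g^2/4\rfloor)$ convex sets containing $0$. It is conjectured there that a bound depending only on $g$ holds for all $f$.

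### New results

Put
$$V=\operatorname{span}\operatorname{rot}(f),\qquad N=V\cap V^\perp .$$
Following [GM], join $e,e'\in E\setminus N$ by an edge when $e\wedge e'\neq0$. Let $E_1,\dots,E_k$ be the components of this graph, and let $V_i=\operatorname{span}E_i$. The images of the $V_i$ in the symplectic space $V/N$ are nonzero, pairwise orthogonal, and span it. Hence $k\le\frac12\dim(V/N)$. Set
$$C_i=\overline{\operatorname{conv}}\,E_i,\qquad C_J=\operatorname{conv}\bigcup_{i\in J}C_i,\qquad C_\emptyset=\{0\}.$$
Each $C_i$ contains $0$ (see §2).

Let $M(k)$ be the largest product of positive integers with sum $k$. Thus $M(0)=M(1)=1$ and, for larger arguments,
$$M(3m)=3^m,\qquad M(3m+1)=4\cdot3^{m-1},\qquad M(3m+2)=2\cdot3^m.$$

**Theorem A.** *For every $f\in\mathrm{Homeo}_0(S)$ there are a partial order on $\{1,\dots,k\}$ and, for each nonempty chain $J$, a compact set $\Omega_J\subset N$, star-shaped about $0$, such that*
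$$\operatorname{rot}(f)=\big(\operatorname{rot}(f)\cap N\big)\ \cup\ \bigcup_J\ \bigcup_{w\in\Omega_J}\operatorname{conv}\big(\{w\}\cup C_J\big).$$
*In particular, the image of $\operatorname{rot}(f)$ in $V/N$ is always a union of at most $M(k)$ compact convex sets containing $0$.*

**Theorem B.**

1. *If $N=0$, then $\operatorname{rot}(f)$ is the union of the sets $C_J$ over the maximal chains $J$. There are at most $M(k)\le M(g)$ of these, and no smaller number of convex sets has union $\operatorname{rot}(f)$.*
2. *If $\dim N=1$, then $\operatorname{rot}(f)$ is a union of at most $2^k\le2^{g-1}$ compact convex sets containing $0$.*

*One of these cases applies whenever $V$ has codimension at most one.*

**Theorem C.** *Let $g\ge2$.*

1. *There is an $f$ with $V=H$ whose rotation set is not a union of fewer than $M(g)$ convex sets.*
2. *For all $r\ge2$ and $m\ge0$ with $m+r\le g$, there is an $f$ with $\dim N=r$ and $\dim(V/N)=2m$ whose rotation set is not a countable union of convex sets. In genus two, $f$ can be the time-one map of a continuous flow with*
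$$\operatorname{rot}(f)=\{xu_1+yu_2:\ x,y\ge0,\ \sqrt x+\sqrt y\le1\},$$
*where $u_1,u_2$ are linearly independent.*

Every subspace of $H$ satisfies $m+r\le g$. So the symplectic type of $V$ forces a finite convex decomposition exactly when $\dim N\le1$. Taking $(m,r)=(g-2,2)$ shows that the conjecture of [G2] fails in every genus, already in codimension two.

Theorem C(1) also corrects the numerical bound of [G2]. That bound equals $M(g)$ for $g\le7$ and is too small for every $g\ge8$; for example, $M(8)=18>16$. The count in [G2] assumes that a path in the acyclic graph of connections is determined by its endpoints, and this fails in the examples of §5. No result of [G1] or [G2] is used below.

The main tool is Proposition 5, which concatenates arbitrary orbit segments that pass through a common class $E_i$, with bounded error in all of $H$. Applying Nielsen–Thurston theory relative to periodic orbits goes back to [LM, Po] and is used in [GM]. The pseudo-metrics below come from global shadowing [Ha, Fa]; see [GT] for recent work when the whole surface is one pseudo-Anosov piece. Ordering classes by connections is an idea of [G1].

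## 2. Pseudo-Anosov pieces

Theorem A is trivial for $k=0$, so assume $k\ge1$. Define seminorms on $H$ by
$$|v|_i=\sup\{|v\wedge e|:\ e\in V_i,\ \|e\|\le1\}.$$
For $e\in E$, we have $|e|_i>0$ if and only if $e\in E_i$. For $v\in V$, we have $v\in N$ if and only if all $|v|_i$ vanish.

We use the following result of Lellouch [Le, Théorème C], in the form stated in [GM, §2].

> If $e,e'\in E$ and $e\wedge e'\ne0$, then every point of $\operatorname{conv}\{0,e,e'\}$ is a limit of rotation vectors of periodic points.

Thus, for $e\in E_i$ and $0<t\le1$, the vector $te$ is a limit of periodic rotation vectors lying in $E_i$. In particular $0\in C_i$.

We can therefore choose a finite union $P_i$ of periodic orbits whose rotation vectors span $V_i$ and form a connected subgraph of $E_i$. Put $P=\bigcup P_i$. We can also choose periodic points $a_i,b_i\notin P$ with rotation vectors in $E_i$ and $\rho(a_i)\wedge\rho(b_i)\ne0$.

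Replacing $f$ by $f^q$ multiplies $\operatorname{rot}(f)$ and $E$ by $q$. So we may pass to powers, and we assume that all these points are fixed.

Give $\Sigma=S\setminus P$ a complete hyperbolic metric of finite area. We use the Nielsen–Thurston classification in its lamination form [Th, Mi, CB]. After passing to a further power, $f$ is isotopic relative to $P$ to a homeomorphism $\phi$ with the following properties.

* There is a finite family $\mathcal R$ of disjoint simple closed geodesics of $\Sigma$ such that $\phi$ preserves each curve and each complementary component $Y$.
* On each $Y$, the map $\phi$ is either the identity outside boundary collars or of pseudo-Anosov type.
* In the second case, $\phi$ preserves two transverse compact geodesic laminations $\Lambda^s,\Lambda^u\subset Y$. They carry nonatomic transverse measures of full support. Applying $\phi$ multiplies the $\Lambda^s$-measure of transversals by some $\lambda>1$, and the $\Lambda^u$-measure by $\lambda^{-1}$.
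* Every half-leaf is dense in its own lamination and has infinite measure for the other one. The complementary regions of either lamination in $Y$ are ideal polygons, once-punctured ideal polygons, and crowns around boundary curves.

A complete geodesic that meets one of these regions and crosses no leaf must run into a spike at one of its ends. This gives the following fact, which also holds with $s$ and $u$ exchanged.

> $(*)$ A complete geodesic that meets $Y$ and does not cross $\Lambda^u$ is asymptotic to a leaf of $\Lambda^u$. Hence it crosses $\Lambda^s$, and its lifts accumulate on every lifted leaf of $\Lambda^u$.

**Lemma 1.** *For each $i$ there is a pseudo-Anosov component $Y_i$ of positive genus such that the image of $H_1(Y_i;\mathbb R)$ in $H$ contains $V_i$.*

*Proof.* Let $\Phi$ be the lift of $\phi$ to $\tilde S$ that commutes with deck transformations. It agrees with $F$ over $P$ and fixes the circle at infinity pointwise.

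Let $\mathcal R_e$ consist of the curves of $\mathcal R$ that are essential in $S$. Distinct lifts of such a curve have distinct endpoints. So $\Phi$ preserves every such lift and both of its sides. It therefore preserves every lift $\tilde Z$ of every component $Z$ of $S\setminus\mathcal R_e$.

It follows that, for $z\in P\cap Z$, the vector $\rho(z)$ comes from $H_1(Z;\mathbb R)$. Classes from different components are orthogonal. By connectedness of the chosen subgraph, $P_i$ lies in a single $Z$, and this $Z$ has positive genus.

Remove from $Z$ the points of $P$ and the maximal discs bounded by inessential curves of $\mathcal R$. What remains is a single component $Y_i$ of $\Sigma\setminus\mathcal R$, and $\pi_1Y_i\to\pi_1Z$ is onto.

Suppose $\phi$ is the identity on $Y_i$ minus collars. The preimage of that set in $\tilde Z$ is connected, so $\Phi$ agrees on it with a deck transformation. This transformation commutes with the nonabelian stabilizer of $\tilde Z$, so it is trivial. Then $\Phi$ preserves every lifted disc in $\tilde Z$, and it fixes the lifts of $P_i$. This contradicts $\rho(z)\ne0$ for $z\in P_i$. ∎

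Let $\hat\Sigma$ be the universal cover of $\Sigma$, with deck group $\Gamma$. Lift the inclusion to $p:\hat\Sigma\to\tilde S$, and choose a lift $\hat f$ with $p\hat f=Fp$. We also write $h$ for $h\circ p$, so that $\Delta_n=h\circ\hat f^n-h$ on $\hat\Sigma$.

Let $d_i^u(x,y)$ be the measure of the lifted leaves of $\Lambda^s(Y_i)$ that separate $x$ from $y$. Define $d_i^s$ in the same way from $\Lambda^u(Y_i)$. These are continuous $\Gamma$-invariant pseudo-metrics, additive along geodesics. For $A\subset\hat\Sigma$, write $d_i^u(A)$ and $d_i^s(A)$ for its diameters. Write $\|A\|$ and $|A|_i$ for the diameters of $h(A)$ with respect to $\|\cdot\|$ and $|\cdot|_i$.

In these pseudo-metrics, $\hat f$ is at bounded distance from a lift of $\phi$. Indeed, isotopy tracks starting close to a puncture stay in a cusp that misses the laminations, and the other tracks form a compact family. So $\hat f$ multiplies $d_i^u$ by $\lambda_i$, and $d_i^s$ by $\lambda_i^{-1}$, up to a bounded additive error. Hence there is $K_0$ such that
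$$
\begin{aligned}
d_i^u(A)\ge K_0&\implies d_i^u(\hat fA)\ge d_i^u(A)+1,\\
d_i^s(A)\ge K_0&\implies d_i^s(\hat f^{-1}A)\ge d_i^s(A)+1.
\end{aligned}\tag{1}
$$
In particular, for any $K\ge K_0$, the condition $d_i^s(A)\le K$ is preserved by $\hat f$, and the condition $d_i^u(A)\le K$ is preserved by $\hat f^{-1}$.

All paths below are compact.

**Lemma 2.** *For every $K$ there is $L$ with the following property. If paths $A,A'\subset\hat\Sigma$ satisfy*
$$d_i^s(A),\ d_i^u(A')\le K\qquad\text{and}\qquad d_i^u(A),\ d_i^s(A')\ge L,$$
*then $A$ meets a $\Gamma$-translate of $A'$.*

*Proof.* Drop the index $i$. Suppose that $A_n,A'_n$ are counterexamples for $L=n^2$. Fix lifted leaves $l^u,l^s$ of $\Lambda^u,\Lambda^s$ crossing at a point $o$.

Join two points of $A_n$ by a geodesic segment $\sigma_n$ of $d^u$-length at least $n^2$. It has a subsegment of $d^u$-length at least $n$ and $d^s$-length at most $K/n$. Choose a $d^u$-midpoint of this subsegment lying over $\Lambda^s$, and translate it into a fixed compact set.

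A subsequence of these subsegments converges to a complete geodesic whose projection meets $Y$ and does not cross $\Lambda^u$. By $(*)$, its translates accumulate on $l^u$. By a diagonal argument, after translating the $A_n$ and passing to a subsequence, the endpoints of $\sigma_n$ converge to the two ends of $l^u$.

Then $\sigma_n$ passes arbitrarily near $o$, so $d^s(o,\cdot)\le2K+1$ on $A_n$ for large $n$. In the same way we arrange that two points of $A'_n$ converge to the ends of $l^s$, and that $d^u(o,\cdot)\le2K+1$ on $A'_n$.

Lifted leaves of $\Lambda^s$ cross $l^u$ arbitrarily far out in both directions, at angles bounded below. They cut off arbitrarily small half-plane neighbourhoods $U_\pm$ of the ends of $l^u$, on which $d^u(o,\cdot)>2K+1$. Similarly, choose half-plane neighbourhoods $U'_\pm$ of the ends of $l^s$ on which $d^s(o,\cdot)>2K+1$. Take all four disjoint.

For large $n$, the path $A_n$ joins $U_-$ to $U_+$ and misses $U'_\pm$. Likewise $A'_n$ joins $U'_-$ to $U'_+$ and misses $U_\pm$. Extend them by rays in these half-planes to the ends of $l^u$ and $l^s$ respectively. These pairs of ends are linked, so the extensions meet. The meeting point can only lie in $A_n\cap A'_n$, a contradiction. ∎

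The pseudo-metrics do not see motion outside $Y_i$. Part (b) of the next lemma nevertheless controls the whole homology.

**Lemma 3.** *For every $L$ there are constants $D,Q_0$ and a function $R(\ell)$ with the following properties.*

*(a) If $d_i^u(A),d_i^s(A)\le L$, then $|A|_i\le D$.*

*(b) Let $|t|\le\ell$. Suppose that $A$ and $\hat f^tA$ both satisfy the hypothesis of (a), and that $|\Delta_t(x)|_i\ge Q_0$ for some $x\in A$. Then $\|A\|\le R(\ell)$.*

*Proof.* Since $Y_i$ has positive genus, its homology is spanned by finitely many nonseparating simple closed geodesics $\alpha\subset Y_i$. By Lemma 1, $|v|_i\le\mathrm{const}\cdot\max_\alpha|[\alpha]\wedge v|$.

Call the lifts of $\alpha$ to $\tilde S$ *walls*, and regard each wall as part of its left side. Let $w_\alpha(x,y)$ be the number of walls separating $p(x)$ from $p(y)$. By equivariance, the signed count differs from $[\alpha]\wedge(h(y)-h(x))$ by a bounded amount. Hence
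$$|h(y)-h(x)|_i\le\mathrm{const}\cdot\big(1+\max_\alpha w_\alpha(x,y)\big).\tag{2}$$

There is an $m$ such that every geodesic segment in $\hat\Sigma$ meeting $2m+1$ lifts of $\alpha$ has $(d_i^u+d_i^s)$-length at least $1/m$. Otherwise, centre counterexamples at their middle crossings and pass to a limit modulo $\Gamma$. Distinct lifts of $\alpha$ are uniformly separated, so the limit is a complete geodesic. It meets $\alpha$ and crosses neither lamination, contradicting $(*)$. Subdividing segments now gives
$$w_\alpha\le\mathrm{const}\cdot(1+d_i^u+d_i^s).\tag{3}$$
Together, (2) and (3) prove (a).

For (b), inequality (3) bounds the $w_\alpha$-diameters of $A$ and $\hat f^tA$ by an integer $m'$ depending only on $L$. By (2), if $Q_0$ is large enough, then $w_\alpha(x,\hat f^tx)\ge2m'+2$ for some $\alpha$.

Let $y\in A$. At least two of these walls also separate $p(y)$ from $F^tp(y)$. Fix a hyperbolic metric on $S$, and put $\delta=\sup_z\operatorname{dist}(z,Fz)$. Then $p(x)$ and $p(y)$ both lie within distance $\ell\delta$ of each of these two walls.

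Distinct walls have no common endpoint, so the intersection of their $\ell\delta$-neighbourhoods is bounded. Modulo deck transformations, only finitely many pairs of walls lie within distance $2\ell\delta$ of each other. So $\operatorname{dist}(p(x),p(y))$, and hence $\|h(x)-h(y)\|$, is bounded in terms of $\ell$. ∎

## 3. Concatenating orbit segments

Let $B\subset\hat\Sigma$ be a path-connected finite union of translates of a closed ideal fundamental polygon. Take it so large that $d_i^u(B),d_i^s(B)\ge K_0$ for all $i$. These diameters and $\|B\|$ are finite, because small horoballs miss the laminations and have bounded image in $\tilde S$.

Let $K$ be the largest of the numbers $d_i^u(B),d_i^s(B)$. Take $L\ge K$ from Lemma 2. Then take $D,Q_0,R(\ell)$ from Lemma 3, with $R(\ell)\ge\|B\|$. By (1), there is $n_0$ such that
$$d_i^u(\hat f^n\gamma B)>2L\quad\text{and}\quad d_i^s(\hat f^{-n}\gamma B)>2L\qquad(n\ge n_0,\ \gamma\in\Gamma).$$

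Call a set *unstable* if all its $d_j^s$-diameters are at most $K$. Call it *stable* if all its $d_j^u$-diameters are at most $K$. The first property is preserved by $\hat f$ and the second by $\hat f^{-1}$. All our choices are symmetric under reversing time and exchanging $s$ with $u$.

**Lemma 4.** *For every $\ell$ there is $t_0$ with the following property. Suppose that $x\in\hat\Sigma$ satisfies $|\Delta_t(x)|_i\ge Q_0$ for some $0\le t\le\ell$, and let $n\ge\max(n_0,\ell)$. Then there is a stable path $W\ni x$ such that:*

*(a) $d_i^s(W)=L$, and $\|W\|,\ \|\hat f^nW\|\le R(\ell)$;*

*(b) $|\hat f^mW|_j\le D$ for all $j$ and all $t_0\le m\le n$.*

*The time-reversed statement also holds.*

*Proof.* Choose $\gamma$ with $\hat f^nx\in\gamma B$. The set $\hat f^{-n}\gamma B$ contains a path $W$ starting at $x$ with $d_i^s(W)=L$. For $0\le m\le n$, the path $\hat f^mW\subset\hat f^{m-n}\gamma B$ is stable, and $d_i^s(\hat f^mW)\le L$ by (1). Lemma 3(b) gives $\|W\|\le R(\ell)$. Also $\|\hat f^nW\|\le\|B\|$. This proves (a), and its time reversal follows in the same way.

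Now let $W'$ be any stable path with $d_j^s(W')=L$. Apply the reversed form of (a) to lifts of the fixed points $a_j$ and $b_j$, with a large time $m$ and a fixed value of $\ell$. By Lemma 2, translates of the two resulting unstable paths meet $W'$, at points $a'$ and $b'$ say. Then
$$\Delta_{-m}(a')=-m\rho(a_j)+O(1),\qquad\Delta_{-m}(b')=-m\rho(b_j)+O(1),$$
with constants independent of $m$ and $W'$. We have $|W'|_j\le D$ and $|\rho(a_j)-\rho(b_j)|_j>0$. Therefore $\|\hat f^{-m}W'\|\to\infty$ as $m\to\infty$, uniformly in $W'$.

Choose $t_0$ so that $\|\hat f^{-m}W'\|>R(\ell)$ for all $m\ge t_0$, all $j$ and all such $W'$. For $t_0\le m\le n$, the stable path $\hat f^mW$ then has no subpath of this kind. So $d_j^s(\hat f^mW)<L$, and Lemma 3(a) gives (b). ∎

Put $Q=Q_0+6D$. A *segment* is a pair $(x,n)$ with $x\in S$; it has length $n$ and displacement $\Delta_n(x)$. Given a *window* $\ell$, we say that the segment

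* *starts in $i$* if $|\Delta_t(x)|_i>Q$ for some $0\le t\le\ell$;
* *ends in $j$* if $|\Delta_{-t}(f^nx)|_j>Q$ for some $0\le t\le\ell$.

If both hold, it *goes from $i$ to $j$*. Enlarging the window preserves these properties. A finite or one-sided infinite sequence of segments is *admissible* if, for any two consecutive terms, the first ends in some class in which the second starts.

**Proposition 5.** *For every window $\ell$ there are $n_*$ and $C_*$ with the following property. For each admissible sequence $(x_m,n_m)_{m\ge1}$ with all $n_m\ge n_*$, there is $z\in S$ such that*
$$\big\|\Delta_{n_m}(f^{n_1+\dots+n_{m-1}}z)-\Delta_{n_m}(x_m)\big\|\le C_*\quad\text{for all }m.$$

*Proof.* Enlarge $\ell$ so that $\ell|\rho(a_i)|_i>Q$ for all $i$. Put $R=R(\ell)$, $n_*=n_0+t_0+\ell$ and $C_*=4R+1$. Admissibility is an open condition on each $x_m$. So we may move the $x_m$ off $P$, changing each displacement by at most $1$, and then lift them to $\hat\Sigma$.

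Call $A$ an *$i$-path* if it is an unstable path with $d_i^u(A)=L$ and $\|A\|\le R$.

*Claim. Let $A$ be an $i$-path, and let $(x,n)$ go from $i$ to $j$, with $n\ge n_*$. Then $\hat f^nA$ contains a $j$-path $A'$ such that $\|\Delta_n-\Delta_n(x)\|\le4R$ on $\hat f^{-n}A'$.*

Take $W$ from Lemma 4. By Lemma 2, after translating $x$ and $W$, there is a point $z\in A\cap W$. Fix $0\le t\le\ell$ with $|\Delta_{-t}(\hat f^nx)|_j>Q$. Lemma 4(a), and Lemma 4(b) at the times $n-t$ and $n$, give
$$\|\Delta_n(z)-\Delta_n(x)\|\le2R,\qquad|\Delta_{-t}(\hat f^nz)|_j>Q_0+4D.\tag{4}$$

We show that $d_j^u(\hat f^nA)\ge L$. For $j=i$ this follows from (1). For $j\ne i$, repeat the construction with a lift of $a_i$ in place of $x$. Since $|\rho(a_i)|_j=0$, we obtain $z'\in A$ with $|\Delta_{-t}(\hat f^nz')|_j\le2D$.

Suppose that $d_j^u(\hat f^nA)<L$. Then $d_j^u(\hat f^{n-t}A)\le L$ by (1). Both paths are unstable, so Lemma 3(a) gives
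$$|\Delta_{-t}(\hat f^nz)-\Delta_{-t}(\hat f^nz')|_j\le2D.$$
This contradicts (4).

We can therefore choose a subpath $A'\subset\hat f^nA$ containing $\hat f^nz$ with $d_j^u(A')=L$. Both $A'$ and $\hat f^{-t}A'$ are unstable and have $d_j^u$-diameter at most $L$. By (4) and Lemma 3(b), $\|A'\|\le R$. Finally, $\Delta_n$ varies by at most $\|A\|+\|A'\|\le2R$ on $\hat f^{-n}A'$. This proves the claim.

A sequence with one term needs no proof. Otherwise the first segment ends in some class $i$. The reversed Lemma 4(a) gives an $i$-path $A_1\ni\hat f^{n_1}x_1$ with $\|\hat f^{-n_1}A_1\|\le R$. Every point of $\hat f^{-n_1}A_1$ then satisfies the first required estimate.

Apply the claim successively to the following segments. This produces nested compact subsets of $\hat f^{-n_1}A_1$ on which the successive estimates hold. For an infinite sequence, take a point of their intersection. For a finite sequence, treat the last segment by the first inequality of (4), whose proof uses no condition at the end of the segment. ∎

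**Corollary 6.** *Suppose that a list of $r$ segments, each of length at least $n_*$, is admissible when repeated periodically. Let $n$ be its total length and $\Delta$ its total displacement. Then $\|\Delta-ne\|\le rC_*$ for some $e\in E$.*

*Proof.* Consider the set of $z$ with $\|\Delta_n(f^{mn}z)-\Delta\|\le rC_*$ for all $m\ge0$. It is compact, forward invariant under $f^n$, and nonempty by Proposition 5. So it carries an $f^n$-ergodic measure $\nu$. The measure $\frac1n\sum_{t<n}f_*^t\nu$ is $f$-ergodic, and its rotation vector is $\frac1n\int\Delta_n\,d\nu$. ∎

## 4. Proofs of Theorems A and B

### The order

For $i\ne j$, write $i\prec j$ if, for some fixed window, there are arbitrarily long segments from $i$ to $j$.

We cannot have $i\prec j\prec i$. Otherwise, fix two long connecting segments and form a cycle by inserting $(a_i,m)$ and $(a_j,m)$. As $m\to\infty$, Corollary 6 gives elements of $E$ converging to $\frac12(\rho(a_i)+\rho(a_j))$. These eventually lie in both $E_i$ and $E_j$, which is impossible.

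Suppose that $i\prec j\prec l$. Concatenate $(a_i,m)$, two connecting segments, and $(a_l,m)$, where $m$ is large and fixed. Proposition 5 gives arbitrarily long segments from $i$ to $l$ with window $m$. So $\prec$ is a strict partial order.

### Segments from a class to itself

**(I)** *For $e\in E_i$ there are a window and, for all large $n$, segments from $i$ to $i$ of length $n$ and displacement $ne+o(n)$.*

Let $\mu$ be an ergodic measure with rotation vector $e$. Choose $\ell$ so that $G=\{|\Delta_\ell|_i>Q\}$ has measure greater than $3/4$. Then $G\cap f^{-(n-\ell)}G$ has measure greater than $1/2$. Since $\Delta_n/n\to e$ in measure, this set contains suitable initial points.

**(II)** *If segments from $i$ to $i$ have a fixed window, lengths tending to infinity, and mean displacements tending to $v$, then $v\in C_i$.*

To such a segment of length $n$, append $(a_i,\lfloor\varepsilon n\rfloor)$. Corollary 6 gives $(v+\varepsilon\rho(a_i))/(1+\varepsilon)\in\overline E$. For all but at most one $\varepsilon>0$, this vector has positive seminorm $|\cdot|_i$, so it lies in $\overline{E_i}$. Now let $\varepsilon\to0$.

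### Proof of Theorem A

Let $J$ be a nonempty chain. Concatenating fixed connecting segments with long segments from (I), in prescribed proportions, shows that
$$C_J\subset\operatorname{rot}(f).\tag{5}$$
Define
$$\Omega_J=\{w\in N:\ \operatorname{conv}(\{w\}\cup C_J)\subset\operatorname{rot}(f)\}.$$
This set is compact. By (5) and $0\in C_J$, it contains $0$ and is star-shaped about $0$. The inclusion $\supset$ in Theorem A holds by definition.

For the other inclusion, let $v=\lim\Delta_{n_q}(x_q)/n_q$ lie outside $N$. After passing to a subsequence, the functions $t\mapsto\Delta_{\lfloor tn_q\rfloor}(x_q)/n_q$ converge uniformly to a Lipschitz path $\xi:[0,1]\to V$ from $0$ to $v$.

Let $X_i$ be the set of times at which $\xi$, taken modulo $\ker|\cdot|_i$, is not locally constant. It is closed and has no isolated points. Put $J=\{i:X_i\ne\emptyset\}$. This is nonempty because $v\notin N$.

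Let $s\in X_i$ and $\varepsilon>0$. For some $\delta>0$ and all large $q$, the orbit of $x_q$ has a subsegment within time $\varepsilon n_q$ of $sn_q$ whose displacement has $|\cdot|_i\ge\delta n_q$. Fix $\ell>2Q/\delta$, and cut this subsegment into at most $n_q/\ell+1$ blocks of length at most $\ell$. For large $q$, one block has displacement with $|\cdot|_i>Q$. Thus:

**(III)** *With a window independent of $q$, we can make a subsegment of the orbit of $x_q$ start in $i$, or end in $i$, within time $\varepsilon n_q$ of $sn_q$.*

Now let $s\in X_i$ and $t\in X_j$ with $s<t$. If $i\neq j$, then (III) gives $i\prec j$. If $i=j$, then (II) and (III), with $\varepsilon\to0$, give $\xi(t)-\xi(s)\in(t-s)C_i$.

Hence $J$ is a chain $i_1\prec\dots\prec i_r$, and the convex hulls $[s_m,t_m]$ of the sets $X_{i_m}$ satisfy
$$s_1<t_1\le s_2<t_2\le\dots\le s_r<t_r.$$
Call $[0,s_1],[t_1,s_2],\dots,[t_r,1]$ the *gaps*. Let $\tau$ be their total length, and let $u$ be the sum of the increments of $\xi$ over them. The interiors of the gaps miss every $X_i$, so $u\in N$. Moreover,
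$$v=u+\sum_m(t_m-s_m)c_m\qquad\text{with }c_m\in C_{i_m}.$$
If $\tau=0$, then $v\in C_J$ and we are done. Otherwise put $w=u/\tau$. Then $v\in\operatorname{conv}(\{w\}\cup C_J)$, and it remains to show that $w\in\Omega_J$.

Fix finitely many vectors $e_a\in\bigcup_{i\in J}E_i$, weights $\beta_a>0$, and a small $\varepsilon>0$. For large $q$, build a sequence of segments as follows.

* Represent each nondegenerate gap by the corresponding subsegment of the orbit of $x_q$. Use (III) to adjust each end adjacent to an interval $[s_m,t_m]$, so that the subsegment starts or ends there in $i_m$.
* Represent each degenerate inner gap by a fixed, sufficiently long connecting segment. Omit degenerate outer gaps.
* For each $a$, insert a segment from (I) for $e_a$, of length $\lfloor\beta_an_q\rfloor$, at the position of its class.

This sequence is admissible, and its window and number of terms do not depend on $q$. Apply Proposition 5, let $q\to\infty$, and then let $\varepsilon\to0$. We obtain
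$$\frac{\tau w+\sum\beta_ae_a}{\tau+\sum\beta_a}\in\operatorname{rot}(f).$$
These vectors are dense in $\operatorname{conv}(\{w\}\cup C_J)$, so $w\in\Omega_J$. This proves the formula.

The image of $\operatorname{rot}(f)$ in $V/N$ is therefore the union of the images of the $C_J$ over maximal chains $J$. Maximal chains are the maximal cliques of the comparability graph. By Moon and Moser [MM], a graph on $k$ vertices has at most $M(k)$ maximal cliques. ∎

### Proof of Theorem B

(1) The formula and the upper bound are contained in Theorem A. For minimality, assume $k\ge1$ and choose $e_i\in E_i$. For each maximal chain $J$, let $v_J$ be the average of the $e_i$ with $i\in J$. If $J\ne J'$, the midpoint of $v_J$ and $v_{J'}$ has $|\cdot|_i>0$ for every $i\in J\cup J'$. Since $J\cup J'$ is not a chain, this midpoint is not in $\operatorname{rot}(f)$. So no convex subset of $\operatorname{rot}(f)$ contains two of the $v_J$.

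(2) Each $\Omega_J$ is now a line segment, possibly a point. So $\operatorname{rot}(f)=(\operatorname{rot}(f)\cap N)\cup U$, where $U$ is the union of at most $2^k-1$ compact convex sets $\operatorname{conv}(\Omega_J\cup C_J)$, all containing $0$. It suffices to show that $\operatorname{rot}(f)\cap N$ is a line segment.

Each set $\Delta_n(S)/n$ is connected and contains $0$. Hence
$$\operatorname{rot}(f)=\bigcap_m\overline{\bigcup_{n\ge m}\Delta_n(S)/n}$$
is a decreasing intersection of continua, and is connected.

Suppose that $v\in\operatorname{rot}(f)\cap N$ and that $\theta v\notin\operatorname{rot}(f)$ for some $0<\theta<1$. The ray $[\theta,\infty)v$ misses $U$, because each piece of $U$ is convex and contains $0$. Its intersection with $\operatorname{rot}(f)$ is therefore open and closed in $\operatorname{rot}(f)$. That intersection contains $v$ but not $0$, a contradiction. ∎

## 5. Proof of Theorem C(1)

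We extend the two-layer example of [G2] to many layers. Write $g=g_1+\dots+g_r$ with $\prod g_a=M(g)$.

**The surface.** View the sphere as the cylinder $(\mathbb R/\mathbb Z)\times\mathbb R$, with coordinates $(x,y)$, together with two poles. For each *layer* $a=1,\dots,r$, choose $g_a$ disjoint rectangles $I_{ab}\times[10a,10a+1]$. Add a handle inside each rectangle, turning it into a one-holed torus $T_{ab}$. The resulting surface has genus $g$, and $H=\bigoplus H_1(T_{ab};\mathbb R)$.

**The map.** Take a smooth vector field equal to $\partial_y$ outside the tori and near their boundaries, slowed down so as to vanish near the poles. Make it vanish also on a disc inside each torus. Let $\varphi$ be its time-one map.

Let $\sigma(x,y)=(x+\chi(y),y)$, where $\chi$ is continuous, is supported in the intervals $[10a+5,10a+6]$, and maps each of them onto $[0,1]$. Put $f_0=\sigma\varphi$.

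Consider two tori $T_{ab}$ and $T_{a+1,b'}$. Choose $x\in\operatorname{int}I_{ab}$ and $x'\in\operatorname{int}I_{a+1,b'}$ close to endpoints, where the field is vertical. Choose $\eta\in(0,1)$ with $\chi(10a+5+\eta)\equiv x'-x\pmod 1$. Then $f_0^{10}$ sends the *departure point* $(x,10a+\eta)$ to the *arrival point* $(x',10a+10+\eta)$. The intermediate iterates lie outside the tori. Do this for all pairs of tori in consecutive layers, keeping all the points distinct.

In each torus, choose two disjoint closed discs $D^+,D^-$ on which the field vanishes. By isotopy extension, there is a homeomorphism $\psi$, isotopic to the identity with support in the interiors of the tori, with these properties in each torus:

* $\psi$ contracts $D^+$ radially onto $\frac12D^+$, and $\psi^{-1}$ contracts $D^-$ radially onto $\frac12D^-$;
* during the isotopy, the two centres trace loops forming a basis of the homology of the torus;
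* $\psi$ sends the arrival points into $D^+\setminus\frac12D^+$, and $\psi^{-1}$ sends the departure points into $D^-\setminus\frac12D^-$.

Put $f=\psi f_0$. Each torus contains a fixed source and a fixed sink whose rotation vectors form a basis of its homology. Hence $V=H$. There is an orbit from the source of each torus to the sink of each torus in the next layer.

**The order.** An isotopy trajectory can leave the interior of a torus only through its top side. After that it never returns to that layer or a lower one. A trajectory that misses the interior of a torus has bounded displacement in the corresponding summand of $H$. Two consequences follow:

* $E\subset\bigcup H_1(T_{ab};\mathbb R)$;
* no vector of $\operatorname{rot}(f)$ has nonzero components in two tori of the same layer.

By the first, and since $E$ contains a basis of each summand, the classes $E_i$ correspond exactly to the tori. By the second and (5), classes in the same layer are incomparable. The connecting orbits persist for every power of $f$, so each class precedes every class of the next layer.

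There are thus $\prod g_a=M(g)$ maximal chains, and Theorem B(1) finishes the proof. ∎

## 6. Proof of Theorem C(2)

We combine two classical devices: inserting stopping points in a torus flow, and gluing two tori along a slit. Orbits pass from one torus to the other through a sequence of gates. Each gate limits how far they can travel and imposes a delay.

### Time changes

Let $\varphi$ be a continuous flow on a compact surface, and let $c$ be a continuous function with values in $[1,\infty]$. Suppose that the integral of $c$ diverges on every nontrivial orbit arc with an endpoint in $\{c=\infty\}$.

The *flow with speed $1/c$* fixes $\{c=\infty\}$ pointwise. It moves any other point $x$ to $\varphi_s(x)$ in time $\int_0^sc(\varphi_tx)\,dt$. This flow is continuous, also at the new fixed points, since the speed tends to $0$ there. The construction applies equally when the flow lines branch at finitely many points where $c=\infty$.

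### A Denjoy flow with a stopping point

Let $\varphi$ be the suspension flow on $\mathbb T^2$ of a Denjoy circle homeomorphism. It has no periodic orbit, and it has a unique invariant probability measure $\mu$. An orbit arc of duration $s$ has homological displacement $se+O(1)$, for a fixed $e\ne0$.

Let $I^+$ be an open wandering interval of the base circle, and let $I\subset I^+$ be a closed arc. The map $(x,s)\mapsto\varphi_s(x)$ identifies $I^+\times\mathbb R$ with an open strip disjoint from $\operatorname{supp}\mu$. Also, $\operatorname{diam}\varphi_s(I)\to0$ as $|s|\to\infty$.

Fix $z\in\operatorname{supp}\mu$. Choose flow boxes $U_n$ around $z$, shrinking to $z$. Take them so small that $U_n$ misses $I\times[-2^n,2^n]$, and that successive passages of any orbit through $U_n$ are at least $2^n$ apart.

Choose continuous functions $b_n\ge0$, supported in $U_n$, with $b_n(z)\ge1$. Require the integral of $b_n$ to be at most $2$ on every passage, and to equal $1$ on each side of $z$ on the passage through $z$. Put $b=1+\sum_{n\ge1}b_n$. This function is continuous into $[1,\infty]$, is infinite only at $z$, and satisfies the divergence condition.

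Every forward or backward time average of $b_n$ starting on $I$ is at most $2^{1-n}$. By unique ergodicity, $\beta=\int b\,d\mu$ is therefore finite, and
$$\frac1s\int_0^sb(\varphi_tx)\,dt\longrightarrow\beta\quad(s\to\pm\infty),\quad\text{uniformly for }x\in I.\tag{6}$$
Applying unique ergodicity to partial sums of $b$ gives, for each $0<\beta'<\beta$, a constant $C_{\beta'}$ with
$$\int_0^sb(\varphi_tx)\,dt\ge\beta's-C_{\beta'}\qquad(x\in\mathbb T^2,\ s\ge0).\tag{7}$$

### The gates

Slit two copies of $\mathbb T^2$ along $I$ and glue them crosswise. This gives a surface $S$ of genus two and a double cover $\pi:S\to\mathbb T^2$, branched over the ends of $I$. The curve $\Theta=\pi^{-1}(I)$ separates the two sheets. Let $e_1,e_2$ and $z_1,z_2$ be the copies of $e$ and $z$ in these sheets.

A lifted flow line changes sheet when it crosses $\Theta$, and this happens at most once. An arc spending $\varphi$-times $s_1,s_2$ in the two sheets has displacement
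$$s_1e_1+s_2e_2+O(1).\tag{8}$$

Let $I'\subset\Theta$ be the open arc along which flow lines pass from sheet 1 to sheet 2. These lines form a strip $I'\times\mathbb R$. Choose open arcs $J_n$, the *gates*, with disjoint closures in $I'$ and converging to a point $m_\infty\in I'$ outside all these closures. Pick $m_n\in J_n$.

Give $\pi^{-1}(I^+\times\mathbb R)$ the lifted flat metric. A *barrier* on a compact subset $G$ of this open set is a function
$$\max\big(0,\ 1/\operatorname{dist}(\cdot,G)-1/\delta\big),$$
where $\delta$ is small enough for the support to be compact; we extend it by zero. Barriers satisfy the divergence condition.

Let $c_0$ be a barrier on the union of $\Theta\setminus\bigcup J_n$ and a small closed disc $D_0$ lying over $(I^+\setminus I)\times\mathbb R$. The integral $\tau_n$ of $c_0$ along $\{m_n\}\times\mathbb R$ is finite.

Choose $p_n,q_n\ge n(1+\tau_n)+2$ such that:

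* $\varphi_{-p_n}(I)$ and $\varphi_{q_n}(I)$ converge to $\{z\}$;
* $p_n/(p_n+q_n)$ accumulates at every point of $[0,1]$.

This is possible because $\operatorname{diam}\varphi_s(I)\to0$ and because, by unique ergodicity, every orbit visits each neighbourhood of $z$ with bounded gaps.

Let $c_n$ be the sum of two functions. The first is a barrier on $\overline{J_n}\times\{-p_n,q_n\}$. The second is finite, continuous and nonnegative, is supported near $\overline{J_n}\times\{0\}$, and has integral
$$T_n=2\beta\sqrt{p_nq_n}$$
along every flow line through $J_n$.

Take the three parts of the support of $c_n$ within flow time $1$ of the levels $-p_n$, $0$ and $q_n$, and so small that they converge to $z_1$, $m_\infty$ and $z_2$ respectively. Arrange also that no flow line meets the supports of two different $c_n$ with $n\ge1$. Set
$$c=b\circ\pi+c_0+\sum_{n\ge1}c_n.$$
The sum is locally finite away from $z_1,z_2,m_\infty$, and at these three points $b\circ\pi+c_0$ already tends to infinity. So $c$ is continuous. It is infinite at the branch points, and it satisfies the divergence condition.

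Let $f$ be the time-one map of the flow with speed $1/c$, and put $u_i=e_i/\beta$. We show that $\operatorname{rot}(f)$ equals
$$X=\{xu_1+yu_2:\ x,y\ge0,\ \sqrt x+\sqrt y\le1\}.$$

### The inclusion $\operatorname{rot}(f)\subset X$

Consider a trajectory of duration $t$ that covers $\varphi$-times $s_1,s_2$ in the two sheets. Then $s_1+s_2\le t$.

If $s_1,s_2>1$, the trajectory passes through some gate $J_n$. The barriers force $s_1\le p_n$ and $s_2\le q_n$, so it suffers a delay $T_n\ge2\beta\sqrt{s_1s_2}$. Otherwise $\sqrt{s_1s_2}\le\sqrt t$. In both cases, (7) gives
$$\beta'\big(\sqrt{s_1}+\sqrt{s_2}\big)^2\le t+C_{\beta'}+2\beta\sqrt t.$$
Divide by $t$, use (8), and let $t\to\infty$ and then $\beta'\to\beta$. This gives $\operatorname{rot}(f)\subset X$.

### The inclusion $X\subset\operatorname{rot}(f)$

Fix $\kappa,\theta\in(0,1)$, and take a subsequence along which $p_n/(p_n+q_n)\to\theta$. For large $n$, the arc $\{m_n\}\times[-\kappa p_n,\kappa q_n]$ misses the support of the barrier in $c_n$. By (6), and since $\tau_n=o(p_n)$, it is traversed in time
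$$\kappa\beta(p_n+q_n)+T_n+o(p_n+q_n).$$
By (8), it follows that
$$\frac{\kappa\,\big(\theta u_1+(1-\theta)u_2\big)}{\kappa+2\sqrt{\theta(1-\theta)}}\in\operatorname{rot}(f).$$
As $\kappa$ runs through $(0,1)$, these vectors fill the open radial segment from $0$ to the arc $\sqrt x+\sqrt y=1$. As $\theta$ varies, they are dense in $X$. Hence $\operatorname{rot}(f)=X$.

The function $\sqrt x+\sqrt y$ is strictly concave. So a convex subset of $X$ contains at most one point of the arc $\sqrt x+\sqrt y=1$, and $X$ is not a countable union of convex sets.

### Higher genus

The flow fixes $D_0$ pointwise. Insert $g-2$ disjoint one-holed tori in $D_0$, and extend $f$ as follows.

* On $m$ of them, use a map isotopic to the identity relative to the boundary, with two fixed points whose rotation vectors span the homology of that torus.
* On $r-2$ others, use the time-one map of a nontrivial flow along parallel nonseparating closed curves, supported in an annulus.
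* Elsewhere, use the identity.

The new rotation set is the union of $X$ with subsets of the homologies of the new tori. Thus $\dim N=r$ and $\dim(V/N)=2m$. Its intersection with $\operatorname{span}(u_1,u_2)$ is still $X$, so it is not a countable union of convex sets. ∎
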